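\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\V}{\mathbf{V}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Nu}{\mathrm{Nu}}
\newcommand{\Ra}{\mathrm{Ra}}
\newcommand{\eps}{\varepsilon}

\title[Optimal growth of principal eigenvalue]{Optimal growth of the principal eigenvalue for elliptic operators with planar incompressible flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how large the Dirichlet principal eigenvalue of $-\dv(a(x)\nabla)+\V\cdot\nabla+c(x)$ can be made, in any smooth bounded planar domain, by an incompressible no-slip flow with $\|\nabla\V\|_{L^p}\le A$. The optimal order is $A^{2/3}$ for $p<2$, $A^{2/3}(\log A)^{-4/3}$ for $p=2$, and $A^{p/(2p-1)}$ for $p>2$. The same method settles the scaling of optimal wall-to-wall heat transport in two dimensions. No steady flow can avoid the logarithmic loss in the construction of Doering and Tobasco, as conjectured by Kumar, while time-periodic flows can. As a consequence, steady planar Rayleigh--B\'enard convection obeys $\Nu\le C\,\Ra^{1/2}(\log\Ra)^{-2}$. The upper bounds rely on a test function built from the stream function and the distance to the boundary.
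\end{abstract}

\maketitle

\section{\bf Introduction}\label{S1}

Consider a population, or a temperature, which diffuses in a bounded region $\Omega$, is carried by a flow $\V$, and is lost at the boundary:
\[
w_t=\dv(a(x)\nabla w)-\V\cdot\nabla w+wf(x,w)\quad\text{in }\Omega,\qquad w=0\quad\text{on }\partial\Omega .
\]
Whether small solutions grow or die out is decided by the principal eigenvalue $\lambda_1(\V)$ of
\begin{equation}\label{eig}
\begin{cases}
-\dv(a(x)\nabla u)+\V\cdot\nabla u+c(x)u=\lambda_1(\V)u&\text{in }\Omega,\\
u>0\ \text{ in }\Omega,\qquad u=0&\text{on }\partial\Omega,
\end{cases}
\end{equation}
where $c(x)=-f(x,0)$.

For a fixed incompressible flow the role of the amplitude is well understood. Berestycki, Hamel and Nadirashvili \cite{BHN} identified the limit of $\lambda_1(A\V)$ as $A\to\infty$ through the first integrals of $\V$. Liu and Lou \cite{LL} proved that $\lambda_1(A\V)$ is nondecreasing in $A\ge0$. See \cite{CKRZ,GLZ,LLZ} for related work on large drifts. Thus stronger stirring never hurts. In the plane, however, the stream function supplies first integrals, so the benefit of any one flow tangent to the boundary saturates. This leaves the quantitative question: \emph{how much can be gained at a given amplitude, if the flow is chosen as well as possible?} We answer it here for all planar domains.

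Throughout, $\Omega\subset\mathbb R^2$ is a bounded domain with smooth boundary. For some $\alpha\in(0,1)$, we assume that $c\in C^\alpha(\bar\Omega)$ and that $a\in C^{1,\alpha}(\bar\Omega)$ is symmetric with $\gamma_1|\xi|^2\le\xi\cdot a(x)\xi\le\gamma_2|\xi|^2$, $\gamma_1>0$. For $1\le p\le\infty$ set
\[
\mathcal V_p(A)=\big\{\V\in C^1(\bar\Omega;\mathbb R^2):\ \dv\V=0,\ \ \V=0\text{ on }\partial\Omega,\ \ \|\nabla\V\|_{L^p(\Omega)}\le A\big\}.
\]
The case $p=2$ is the physical one, since $\|\nabla\V\|_{L^2}^2$ is proportional to the power needed to maintain the flow against viscosity. We also consider the mean exit time $\tau_\V$, which solves
\begin{equation}\label{exit}
-\dv(a(x)\nabla\tau_\V)+\V\cdot\nabla\tau_\V=1\ \text{ in }\Omega,\qquad\tau_\V=0\ \text{ on }\partial\Omega .
\end{equation}
For $A\ge2$ define
\[
R_p(A)=\begin{cases}
A^{2/3},&1\le p<2,\\
A^{2/3}(\log A)^{-4/3},&p=2,\\
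A^{p/(2p-1)},&2<p\le\infty,
\end{cases}
\]
with the exponent $1/2$ when $p=\infty$. Our first result reads as follows.

\begin{theorem}\label{th1}
Let $1\le p\le\infty$. There are constants $C$ and $A_0$, depending only on $\Omega,a,c$ and $p$, such that for all $A\ge A_0$:

\smallskip
\noindent{\rm(i)} $\displaystyle C^{-1}R_p(A)\le\sup_{\V\in\mathcal V_p(A)}\lambda_1(\V)\le CR_p(A)$;

\smallskip
\noindent{\rm(ii)} $\displaystyle \frac{C^{-1}}{R_p(A)}\le\inf_{\V\in\mathcal V_p(A)}\int_\Omega\tau_\V\,dx\le\frac{C}{R_p(A)}$.
\end{theorem}

The standard boundary layer argument suggests the rate $A^{p/(2p-1)}$. Theorem \ref{th1} says that this is correct exactly when $p>2$. It fails by a logarithm at $p=2$ and by a power for $p<2$.

The minimization of exit times is known as optimal cooling \cite{MDTY,IV,T}. For the disc and $p=2$, Tobasco \cite{T} placed the infimum in (ii) between multiples of $A^{-2/3}$ and $A^{-2/3}(\log A)^{4/3}$. Part (ii) closes this gap.

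The same gap is best known in the wall-to-wall transport problem of Hassanzadeh, Chini and Doering \cite{HCD}. Let $D=(\mathbb R/l\mathbb Z)\times(0,1)$, with coordinates $(x,z)$. Let $\V$ be an incompressible flow in $D$ which vanishes on both walls and is steady or time-periodic. Let $T$ be the steady or time-periodic solution of
\begin{equation}\label{heat}
T_t+\V\cdot\nabla T=\Delta T,\qquad T|_{z=0}=1,\qquad T|_{z=1}=0 .
\end{equation}
Write $\langle\cdot\rangle$ for the average over space and time. The mean heat flux through the channel is the Nusselt number $\Nu=\langle|\nabla T|^2\rangle$.

Under the constraint $\langle|\nabla\V|^2\rangle\le A^2$, with $A$ large, every flow satisfies $\Nu\le CA^{2/3}$. Doering and Tobasco \cite{TD,DT} constructed steady planar flows with
\begin{equation}\label{DT}
\Nu\ge C^{-1}A^{2/3}(\log A)^{-4/3},
\end{equation}
and left open whether the logarithm is needed. Kumar \cite{K} removed it in three dimensions. He attributed it to the topology of the plane, conjectured that steady planar flows cannot avoid it, and suggested that unsteady ones might. The next two theorems confirm both expectations.

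\begin{theorem}\label{th2}
Let $1\le p\le\infty$ and $A\ge2$. Every steady incompressible flow $\V\in C^1(\bar D)$ which vanishes on the walls and satisfies $\langle|\nabla\V|^p\rangle^{1/p}\le A$ has
\[
\Nu\le CR_p(A),
\]
where $C$ depends only on $p$. In particular, \eqref{DT} is optimal among steady planar flows.
\end{theorem}

\begin{theorem}\label{th3}
Let $1<p<\infty$ and $l=1$. For every large $A$ there is a smooth time-periodic incompressible flow in $D$, vanishing near the walls, with
\[
\langle|\nabla\V|^p\rangle^{1/p}\le A\qquad\text{and}\qquad\Nu\ge C^{-1}A^{p/(2p-1)},
\]
where $C$ depends only on $p$.
\end{theorem}

Hence at large power the best planar flows are unsteady. They transport heat at the rate $A^{2/3}$, and beat all steady flows by a factor of order $(\log A)^{4/3}$.

Theorem \ref{th2} also applies to natural convection, where \eqref{heat} is coupled to the momentum equation. In the steady case this is
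\begin{equation}\label{RB}
\mathrm{Pr}^{-1}\,\V\cdot\nabla\V+\nabla\Pi=\Delta\V+\Ra\,T\mathbf e_z,\qquad\dv\V=0,
\end{equation}
with a pressure $\Pi$ periodic in $x$.

\begin{corollary}\label{cor}
There is an absolute constant $C$ such that, for all $\Ra\ge2$, $\mathrm{Pr}>0$ and $l>0$, every smooth steady solution of \eqref{heat}, \eqref{RB} in $D$ with no-slip walls satisfies
\[
\Nu\le C\,\Ra^{1/2}(\log\Ra)^{-2}.
\]
\end{corollary}

The classical bound for no-slip walls, valid also for unsteady and three-dimensional solutions, is $\Nu\le C\Ra^{1/2}$ \cite{H,DC}. We know of no earlier improvement of its order that is uniform in $\mathrm{Pr}$, even for steady planar solutions. For large $\mathrm{Pr}$ see \cite{CNO}. The corollary shows in particular that such solutions cannot follow Kraichnan's law $\Nu\sim\Ra^{1/2}(\log\Ra)^{-3/2}$ \cite{Kr}.

The upper bounds come from inserting one test function into the min-max principle for $\lambda_1$ \cite{DV,Ho,LL} and into its analogue for $\Nu$ \cite{DT}. Let $\psi$ be the stream function and $d$ the distance to the boundary. A function of $d$ alone gives only $A^{2/3}$ when $p=2$. A function of $\psi$ alone is a first integral, as in \cite{BHN}, but its gradient may be large along streamlines that run far into the domain. We use instead a logarithmic cutoff in the variable
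\[
\psi^2+Ud ,
\]
where $U$ is a parameter. This combination is suggested by the boundary layer scaling for cellular flows \cite{C,FP}, but our estimates need no information about the streamlines. The flows for the lower bound in Theorem \ref{th1} are hierarchies of rolls, an idea due to Busse \cite{B} and Doering and Tobasco \cite{DT}. We give a version with the pointwise control that an eigenvalue requires.

The paper is arranged as follows. Section \ref{S2} introduces the test function and estimates its energy. Theorem \ref{th1} is proved in Section \ref{S3}. Theorems \ref{th2} and \ref{th3} and Corollary \ref{cor} are proved in Section \ref{S4}. Section \ref{S5} lists some open questions. The letter $C$ denotes constants that are independent of $A$ and $\V$ and may change from line to line.

\section{\bf Properties of the test function $\eta$}\label{S2}

Let $d=\dist(\cdot,\partial\Omega)$. Fix $d_0>0$ so small that normal coordinates are smooth on the closure of $\Omega_0=\{d<d_0\}$. In particular,
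\begin{equation}\label{coarea}
\int_{\Omega_0}g(d)\,dx\le C\int_0^{d_0}g(t)\,dt\qquad\text{for all }g\ge0 .
\end{equation}
Write $\nabla^\perp=(-\partial_2,\partial_1)$, and let $\V\in\mathcal V_p(A)$. Its extension by zero is divergence free in $\mathbb R^2$. So $\V=\nabla^\perp\Psi$ for some $\Psi\in C^2(\bar\Omega)$ which is constant on each boundary curve. On each component of $\Omega_0$, let $\psi$ be $\Psi$ minus its value on the adjacent boundary curve. Then $\psi=0$ on $\partial\Omega$.

\subsection{Definition and transport identities}
Fix a smooth nondecreasing function $\zeta$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Take parameters
\begin{equation}\label{par}
\kappa\ge1,\qquad M\ge1,\qquad U\ge2\kappa e^M/d_0,
\end{equation}
and put $F(y)=\zeta\big(M^{-1}\log(y/\kappa)\big)$, $F(0)=0$. In $\Omega_0$ define
\[
\eta=F(\psi^2+Ud),\qquad K=U\int_0^\infty F'(t^2+Ud)\,dt .
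\]
Both are constant where $d\ge d_0/2$, and we extend them by $\eta=1$, $K=0$ to the rest of $\Omega$. Then $\eta\in C_c^2(\Omega)$. The function $K$ measures how far $\eta$ is from being a first integral.

\begin{lemma}\label{L1}
There are vector fields $\G_1,\G_2\in C_c^1(\Omega)$ such that
\[
\V\cdot\nabla\eta=\dv\G_1,\quad|\G_1|\le K,\qquad\qquad\V\cdot\nabla(\eta^2)=\dv\G_2,\quad|\G_2|\le2\eta K .
\]
\end{lemma}

\begin{proof}
For $j=1,2$ set
\[
\G_j=-U\Big(\int_0^\psi(F^j)'(t^2+Ud)\,dt\Big)\nabla^\perp d\quad\text{in }\Omega_0,
\]
and $\G_j=0$ elsewhere. These fields vanish where $d\ge d_0/2$ and where $\psi^2+Ud\le\kappa$, so they belong to $C_c^1(\Omega)$. Since $\nabla^\perp d$ is divergence free and orthogonal to $\nabla d$, only the dependence on $\psi$ contributes to the divergence:
\[
\dv\G_j=-U(F^j)'(\psi^2+Ud)\,\nabla\psi\cdot\nabla^\perp d=U(F^j)'(\psi^2+Ud)\,\V\cdot\nabla d=\V\cdot\nabla(\eta^j).
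\]
The last step uses $\V\cdot\nabla\psi=0$. The bound on $\G_1$ is immediate. For $\G_2$, note that $F(t^2+Ud)\le\eta$ when $|t|\le|\psi|$.
\end{proof}

\subsection{Energy estimates}
All of our upper bounds are expressed through
\[
\mathcal E=\int_\Omega\big(|\nabla\eta|^2+K^2\big)\,dx .
\]

\begin{lemma}\label{L2}
Let $s=(\kappa+Ud)^{1/2}$ and $\Sigma=\{Ud\le\kappa e^M\}$. Then
\[
\mathcal E\le C\Big(\frac UM+\frac I{M^2}\Big),\qquad\text{where}\quad I=\int_\Sigma\frac{|\nabla\psi|^2}{s^2+\psi^2}\,dx .
\]
\end{lemma}

\begin{proof}
The function $F'$ is supported in $[\kappa,\kappa e^M]$, and there $F'(y)\le C/(M(\kappa+y))$. So $\nabla\eta$ and $K$ vanish outside $\Sigma$. In $\Sigma$,
\[
|\nabla\eta|^2\le\frac C{M^2}\Big(\frac{|\nabla\psi|^2}{s^2+\psi^2}+\frac{U^2}{s^4}\Big),\qquad K\le\frac{CU}M\int_0^\infty\frac{dt}{s^2+t^2}\le\frac{CU}{Ms}.
\]
By \eqref{coarea}, $\int_\Sigma U^2s^{-4}\,dx\le CU/\kappa\le CU$, and $\int_\Sigma s^{-2}\,dx\le CU^{-1}\log(1+e^M)\le CM/U$. The lemma follows.
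\end{proof}

The next result is the central estimate of the paper.

\begin{proposition}\label{P1}
Let $A$ be large. The parameters in \eqref{par} can be chosen so that $\mathcal E\le CR_p(A)$ for every $\V\in\mathcal V_p(A)$.
\end{proposition}

\begin{proof}
In each case below, \eqref{par} holds once $A$ is large.

\smallskip
\noindent\emph{Case $p=2$.} Take $\kappa=1$ and $M=\log(Ud_0/2)$, so that $\Sigma=\{d\le d_0/2\}$. Let $\vartheta\ge0$ be a fixed smooth function, equal to $1$ on $[0,d_0/2]$ and to $0$ near $d_0$. Put
\[
H=\vartheta(d)\,\frac1s\arctan\frac\psi s .
\]
Then $H$ vanishes on $\partial\Omega_0$, $|H|\le C/s$, and
\[
\nabla H=\vartheta(d)\frac{\nabla\psi}{s^2+\psi^2}+H_d\nabla d,
\]
where $H_d$ is the derivative in $d$ at fixed $\psi$. We have
\[
\Big|\partial_s\Big(\frac1s\arctan\frac\psi s\Big)\Big|\le\frac C{s^2},\qquad\frac{\partial s}{\partial d}=\frac U{2s}\le\frac s{2d},\qquad|\vartheta'(d)|\le\frac Cd,
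\]
so $|H_d|\le C/(sd)$. The identity $\int_{\Omega_0}\nabla\psi\cdot\nabla H\,dx=-\int_{\Omega_0}H\Delta\psi\,dx$ now gives
\[
I\le C\int_{\Omega_0}\Big(|\nabla\V|+\frac{|\V|}d\Big)\frac{dx}s .
\]
As $\V=0$ on $\partial\Omega$, Hardy's inequality along the normals yields $\|\V/d\|_{L^2(\Omega_0)}\le CA$. By the Cauchy--Schwarz inequality and \eqref{coarea},
\[
I\le CA\Big(\int_0^{d_0}\frac{dt}{1+Ut}\Big)^{1/2}\le CA\,(M/U)^{1/2}.
\]
Lemma \ref{L2} therefore gives
\[
\mathcal E\le C\big(UM^{-1}+AU^{-1/2}M^{-3/2}\big).
\]
Choose $U=A^{2/3}(\log A)^{-1/3}$. Then $M$ is comparable to $\log A$, and both terms are of order $A^{2/3}(\log A)^{-4/3}$.

\smallskip
\noindent\emph{Case $1\le p<2$.} Take $M=1$, $U=A^{2/3}$ and $\kappa=Ud_0/(2e)$. Since $\nabla\Psi=0$ on $\partial\Omega$, for every constant $b$ we have
\[
\int_\Omega\frac{|\nabla\Psi|^2}{\kappa+(\Psi-b)^2}\,dx=-\frac1{\sqrt\kappa}\int_\Omega\Delta\Psi\,\arctan\frac{\Psi-b}{\sqrt\kappa}\,dx\le\frac{C\|\nabla\V\|_{L^1}}{\sqrt\kappa}.
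\]
Summing over the boundary values $b$ of $\Psi$ gives $I\le CAU^{-1/2}$. Hence $\mathcal E\le CA^{2/3}$.

\smallskip
\noindent\emph{Case $p>2$.} Take $\kappa=M=1$ and $U=R_p(A)$, so that $\Sigma=\{d\le e/U\}$. By the inequalities of Poincar\'e and H\"older,
\[
I\le\int_\Sigma|\V|^2\,dx\le CU^{-2}\int_\Sigma|\nabla\V|^2\,dx\le CU^{-3+2/p}A^2=CU .
\]
Hence $\mathcal E\le CU$.
\end{proof}

\begin{remark}\label{R1}
Everything in this section applies to the lower wall of the channel $D$. Take $d=z$, $d_0=1$, and let $\psi=\Psi$ be the stream function that vanishes at $z=0$. It is periodic in $x$, because there is no net flux through horizontal lines. Then $\eta=0$ near $z=0$ and $\eta=1$ for $z\ge1/2$. If integrals are replaced by averages over $D$, all constants depend only on $p$, and not on $l$.
\end{remark}

\section{\bf Optimal growth of principal eigenvalue}\label{S3}

\subsection{Upper bound}\label{S31}
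Let $\V\in\mathcal V_p(A)$, and take $\eta$ from Proposition \ref{P1}. Let $u$ solve \eqref{eig} and put $v=\log u$. Multiplying \eqref{eig} by $\eta^2/u$ and integrating, we get
\[
\int_\Omega(\lambda_1(\V)-c)\eta^2\,dx=\int_\Omega\big(2\eta\nabla\eta\cdot a\nabla v-\eta^2\nabla v\cdot a\nabla v+\eta^2\V\cdot\nabla v\big)\,dx .
\]
By Lemma \ref{L1}, $\int_\Omega\eta^2\V\cdot\nabla v\,dx=\int_\Omega\G_2\cdot\nabla v\,dx$. So the right side is at most
\[
\int_\Omega\Big(2(\gamma_2|\nabla\eta|+K)\,\eta|\nabla v|-\gamma_1\eta^2|\nabla v|^2\Big)dx\le\frac1{\gamma_1}\int_\Omega(\gamma_2|\nabla\eta|+K)^2\,dx\le C\mathcal E .
\]
Since $\eta=1$ on the fixed set $\{d\ge d_0/2\}$, we conclude that
\begin{equation}\label{up1}
\lambda_1(\V)\le C\mathcal E+\max|c|\le CR_p(A).
\end{equation}

Next, test \eqref{exit} with $\tau_\V$ and with $\eta$. Using Lemma \ref{L1}, we find
\[
\int_\Omega\tau_\V\,dx=\int_\Omega\nabla\tau_\V\cdot a\nabla\tau_\V\,dx,\qquad\int_\Omega\eta\,dx=\int_\Omega(a\nabla\eta+\G_1)\cdot\nabla\tau_\V\,dx .
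\]
By the Cauchy--Schwarz inequality, $(\int_\Omega\eta\,dx)^2\le C\mathcal E\int_\Omega\tau_\V\,dx$. Therefore
\begin{equation}\label{up2}
\int_\Omega\tau_\V\,dx\ge C^{-1}/R_p(A).
\end{equation}

\subsection{Lower bound}
For $h\in C_c^\infty(\Omega)$ and $w\in H_0^1(\Omega)$ define
\[
\mathcal Q(w)=\int_\Omega\Big(\nabla w\cdot a\nabla w+\big(\V\cdot\nabla h-\nabla h\cdot a\nabla h\big)w^2\Big)dx .
\]
If $u\in C^2(\bar\Omega)$ vanishes on $\partial\Omega$, then integration by parts and $\dv\V=0$ give
\begin{equation}\label{conj}
\int_\Omega\big(-\dv(a\nabla u)+\V\cdot\nabla u\big)\,ue^{-2h}\,dx=\mathcal Q(ue^{-h}).
\end{equation}
It is thus enough to find $\V$ and $h$ for which the symmetric form $\mathcal Q$ is large. We do so first in the rectangle $Q=(0,1)\times(0,2)$, with coordinates $(x,z)$. Let
\[
B_p(\lambda)=\lambda^{3/2}\ \ (p<2),\qquad B_2(\lambda)=\lambda^{3/2}(\log\lambda)^2,\qquad B_p(\lambda)=\lambda^{2-1/p}\ \ (p>2).
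\]

\begin{proposition}\label{P2}
For every $\lambda\ge2$ there are $\phi,g\in C_c^\infty(Q)$, with $|g|\le C$, such that
\begin{equation}\label{mod1}
\int_Q\Big(|\nabla w|^2+\big(\nabla^\perp\phi\cdot\nabla g-|\nabla g|^2\big)w^2\Big)\ge\lambda\int_Qw^2
\end{equation}
for every Lipschitz function $w$ vanishing on $\{z=0\}\cup\{z=2\}$, and
\begin{equation}\label{mod2}
\Big\|\,|\nabla^2\phi|+\frac{|\nabla\phi|}{\dist(\cdot,\partial Q)}\Big\|_{L^p(Q)}\le CB_p(\lambda).
\end{equation}
Here $C$ depends only on $p$.
\end{proposition}

\begin{proof}
Let $\sigma\in[-1,1]$ and $\eps\in(0,1)$, to be fixed later. In Steps 1 and 2 the constants are absolute.

\smallskip
\noindent\emph{Step 1: the construction.} Put $\rho=2^{\sigma-2}$ and $z_k=\rho^k$. Let $n$ be the least integer with $z_n\le\eps/\lambda$. For $0\le k\le n$ put
\[
r_k=2^{-\sigma k}\Big/\sum_{j=0}^n2^{-\sigma j},\qquad\ell_k=2^{-k}\ell_0 .
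\]
Here $1/\ell_0$ is an integer chosen so that $\frac14\le\ell_0^2\lambda/(\eps r_0)\le1$. Since $r_kz_k=4^{-k}r_0$ and $z_k\ge\rho\eps/\lambda$, we have
\begin{equation}\label{scales}
\frac{\eps r_kz_k}{4\lambda}\le\ell_k^2\le\frac{\eps r_kz_k}\lambda,\qquad\ell_k\le Cz_k .
\end{equation}

Fix $\chi\in C_c^\infty(-1,1)$, equal to $1$ near $0$, with $\sum_{k\in\mathbb Z}\chi(t-k)^2\equiv1$. For $0<z\le1$ let $\chi_k(z)=\chi(\log z/\log\rho-k)$. Then $\chi_k$ is supported in $(z_{k+1},z_{k-1})$, and $|\chi_k^{(j)}|\le Cz_k^{-j}$ for $j\le2$. The sum $\Theta=\sum_{k=0}^n\chi_k^2$ equals $1$ on $[z_n,1]$. Define
\[
\mu(z)=\sum_{k=0}^n\frac{r_k}{z_k}\chi_k(z)^2,\qquad m(z)=\int_z^1(1+\mu(t))\,dt .
\]
Because $\sum r_k=1$, we have $|m^{(j)}(z)|\le Cz^{-j}$ for $j=0,1,2$.

Fix a smooth $1$-periodic function $\beta$, supported in $(\frac18,\frac14)+\mathbb Z$, with $\int_0^1(\beta')^2=1$. The supports of $\beta(x)$ and $\beta(2x)$ are disjoint. For $z\le1$ set $\phi=\sum_{k=0}^n\phi_k$ and $g=\sum_{k=0}^ng_k$, where
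\begin{align*}
\phi_k&=X_k(z)\,\ell_k\,\beta(x/\ell_k),& X_k&=-\frac{\lambda m\chi_k}{\eps r_k},\\
g_k&=Y_k(z)\,\beta'(x/\ell_k),& Y_k&=\eps r_k\chi_k .
\end{align*}
Terms with different indices have disjoint supports: in $x$ if the indices are adjacent, and in $z$ otherwise. Near $z=1$ only the term $k=0$ is present, with $X_0$ a multiple of $1-z$ and $Y_0$ constant. We may therefore extend $\phi$ oddly and $g$ evenly across $z=1$, and obtain functions in $C_c^\infty(Q)$ with $|g|\le C$. The functions $J=\nabla^\perp\phi\cdot\nabla g$ and $|\nabla g|^2$ are even about $z=1$. So it suffices to prove \eqref{mod1} on the lower half $Q_-=(0,1)^2$.

\smallskip
\noindent\emph{Step 2: proof of \eqref{mod1}.} By disjointness of supports, $J=\sum_kJ_k$, where
\[
J_k=X_kY_k'\,\beta'(x/\ell_k)^2-X_k'Y_k\,(\beta\beta'')(x/\ell_k).
\]
The function $J_k$ is $\ell_k$-periodic in $x$, has mean $(X_kY_k)'$, and satisfies $|J_k|\le C\lambda/z_k$. Hence
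\[
J=q'(z)+\partial_xE,\qquad q=-\lambda m\Theta,\qquad E=\sum_kE_k,
\]
where $E_k=\int_0^x\big(J_k-(X_kY_k)'\big)\,dx$. Each $E_k$ vanishes at $x=0$ and $x=1$, and $|E_k|\le C\lambda\ell_k/z_k$. Moreover $|\nabla g_k|\le C\eps r_k/\ell_k$. By \eqref{scales},
\[
E_k^2+|\nabla g_k|^2\le C\eps\lambda r_k/z_k,
\]
and the left side vanishes unless $z\in\operatorname{supp}\chi_k$.

On $[z_n,1]$ we have $q'=\lambda(1+\mu)$. Consecutive values of $r_k/z_k$ are comparable, so $E^2+|\nabla g|^2\le C\eps\lambda\mu$ there. On $(0,z_n)$ only the term $k=n$ is present, and $|q'|+E^2+|\nabla g|^2\le C\lambda/z_n$. For small $\eps$ it follows that
\[
q'-E^2-|\nabla g|^2\ge\lambda-\frac{C\lambda}{z_n}\mathbf 1_{\{z<z_n\}}\qquad\text{in }Q_- .
\]
Integration by parts in $x$ gives
\[
\int_{Q_-}w^2\partial_xE=-2\int_{Q_-}Eww_x\ge-\int_{Q_-}\big(w_x^2+E^2w^2\big).
\]
Since $w=0$ at $z=0$, we also have $\int_{\{z<z_n\}}w^2\le z_n^2\int_{Q_-}w_z^2$. Altogether,
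\[
\int_{Q_-}\Big(|\nabla w|^2+(J-|\nabla g|^2)w^2\Big)\ge\lambda\int_{Q_-}w^2+(1-C\lambda z_n)\int_{Q_-}w_z^2 .
\]
As $\lambda z_n\le\eps$, we can fix an absolute $\eps$ for which \eqref{mod1} holds.

\smallskip
\noindent\emph{Step 3: proof of \eqref{mod2}.} The support of $\phi_k$ has area at most $Cz_k$, and its distance from $\partial Q$ is at least $C^{-1}\ell_k$. On it, by \eqref{scales}, the function in \eqref{mod2} is bounded by
\[
\frac{C\lambda}{r_k\ell_k}\le C\lambda^{3/2}r_k^{-3/2}z_k^{-1/2}.
\]
So the norm in \eqref{mod2} is at most $C\lambda^{3/2}$ times the $\ell^p$ norm of the sequence $e_k=r_k^{-3/2}z_k^{1/p-1/2}$, $0\le k\le n$. This sequence is geometric, with ratio $2^{3\sigma/2+(\sigma-2)(1/p-1/2)}$.

If $p=2$, take $\sigma=0$. Then $e_k=(n+1)^{3/2}$, and the norm is $(n+1)^2\le C(\log\lambda)^2$.

If $p<2$, take $\sigma>0$ so small that the ratio is less than $1$. Then $r_0\ge1-2^{-\sigma}$, and the norm is at most $Ce_0\le C$.

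If $p>2$, take $\sigma<0$ so close to $0$ that the ratio exceeds $1$. Then $r_n\ge1-2^{\sigma}$, and the norm is at most $Ce_n\le C\lambda^{1/2-1/p}$.
\end{proof}

The following lemma carries the construction over to $\Omega$.

\begin{lemma}\label{L3}
There are finitely many orientation-preserving diffeomorphisms $\Phi_j:Q\to\Omega_j$ onto disjoint open sets, which cover $\Omega$ up to a null set, such that
\[
|D\Phi_j|+|(D\Phi_j)^{-1}|\le C,\qquad|D^2\Phi_j|\le C/\dist(\cdot,\partial Q),
\]
and the Lipschitz extension of $\Phi_j$ maps both horizontal sides of $Q$ into $\partial\Omega$.
\end{lemma}

\begin{proof}
Let $P$ be an axis-parallel square with as many axis-parallel square holes as $\Omega$ has holes. At a corner of $P$ with interior angle $\theta_0$, use the chart given in polar coordinates by $(r,\theta)\mapsto(r,\pi\theta/\theta_0)$. With these charts $\bar P$ is a smooth compact surface of genus zero, with the same number of boundary curves as $\Omega$. By the classification of surfaces there is an orientation-preserving diffeomorphism $\Phi:\bar P\to\bar\Omega$.

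The corner charts are homogeneous of degree one. So in the Euclidean coordinates of $P$, both $D\Phi$ and its inverse are bounded, and $|D^2\Phi|$ is at most $C$ divided by the distance to the corners. The vertical lines through the corners cut $P$ into rectangles whose horizontal sides lie in $\partial P$. Compose $\Phi$ with the diagonal affine maps from $Q$ onto these rectangles.
\end{proof}

\noindent{\bf Proof of Theorem \ref{th1}.}
In view of \eqref{up1} and \eqref{up2}, it remains to exhibit a good flow. By Lemma \ref{L3} there is $\gamma\in(0,1)$ such that, for every $j$, with $\hat w=w\circ\Phi_j$ and for all nonnegative weights $\omega$,
\[
\gamma\int_Q|\nabla\hat w|^2\hat\omega\le\int_{\Omega_j}(\nabla w\cdot a\nabla w)\,\omega\le\frac1\gamma\int_Q|\nabla\hat w|^2\hat\omega,\qquad\int_Q\hat w^2\ge\gamma\int_{\Omega_j}w^2,
\]
where $\hat\omega=\omega\circ\Phi_j$. Take $\phi$ and $g$ from Proposition \ref{P2}. On each $\Omega_j$ set
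\[
\V=\nabla^\perp(\phi\circ\Phi_j^{-1}),\qquad h=\gamma\,g\circ\Phi_j^{-1},
\]
and extend both by zero. They are smooth and compactly supported in $\Omega$. By \eqref{mod2}, $\|\nabla\V\|_{L^p}\le CB_p(\lambda)$.

The quantity $\V\cdot\nabla h$ is a Jacobian determinant, so
\[
\int_{\Omega_j}(\V\cdot\nabla h)\,w^2=\gamma\int_Q(\nabla^\perp\phi\cdot\nabla g)\,\hat w^2 .
\]
Thus, for $w\in C^1(\bar\Omega)$ vanishing on $\partial\Omega$, the contribution of $\Omega_j$ to $\mathcal Q(w)$ is at least $\gamma$ times the left side of \eqref{mod1} for $\hat w$. Summing over $j$ gives
\[
\mathcal Q(w)\ge\gamma^2\lambda\int_\Omega w^2\,dx .
\]
Applying \eqref{conj} to the principal eigenfunction, we get $\lambda_1(\V)\ge\gamma^2\lambda-\max|c|$. Applying it to $\tau_\V\ge0$, and using $|h|\le C$, we get
\[
\int_\Omega\tau_\V\,dx\ge C^{-1}\lambda\int_\Omega\tau_\V^2\,dx\ge C^{-1}\lambda\Big(\int_\Omega\tau_\V\,dx\Big)^2,
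\]
so $\int_\Omega\tau_\V\,dx\le C/\lambda$. Finally, let $\lambda$ be a sufficiently small fixed multiple of $R_p(A)$. Then $CB_p(\lambda)\le A$ for all large $A$, so that $\V\in\mathcal V_p(A)$. This proves (i) and (ii). \qed

\section{\bf Optimal heat transport between two walls}\label{S4}

\subsection{Steady flows}\mbox{}

\smallskip
\noindent{\bf Proof of Theorem \ref{th2}.}
Since $R_p$ is bounded below by a positive constant on $[2,\infty)$, it suffices to treat large $A$. Take $\eta$ and $\G_1$ as in Remark \ref{R1}. The function $\theta=T-(1-\eta)$ vanishes on both walls and satisfies
\[
\V\cdot\nabla\theta-\dv\G_1=\Delta\theta-\Delta\eta .
\]
Testing with $\theta$ gives $\langle\nabla\eta\cdot\nabla\theta\rangle=\langle|\nabla\theta|^2\rangle+\langle\G_1\cdot\nabla\theta\rangle$. Consequently
\[
\Nu=\langle|\nabla\theta-\nabla\eta|^2\rangle=\langle|\nabla\eta|^2\rangle-2\langle\G_1\cdot\nabla\theta\rangle-\langle|\nabla\theta|^2\rangle\le\langle|\nabla\eta|^2+K^2\rangle .
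\]
By Proposition \ref{P1} and Remark \ref{R1}, the right side is at most $CR_p(A)$. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{cor}.}
Write $\V=(V_1,V_2)$. Testing \eqref{heat} with $T-1+z$ gives $\Nu-1=\langle V_2T\rangle$. Testing \eqref{RB} with $\V$ then gives
\[
\langle|\nabla\V|^2\rangle=\Ra\,(\Nu-1).
\]
We may assume $\Nu\ge2$. Apply Theorem \ref{th2} with $p=2$ and $A^2=\Ra\,\Nu$. Since $\log A\ge\frac12\log\Ra$, we obtain $\Nu^3\le C\,\Ra\,\Nu\,(\log\Ra)^{-4}$, which is the assertion. \qed

\subsection{Time-periodic flows}
In a steady planar flow, two rising hot streams cannot merge without cutting off the cold stream between them. An unsteady flow can carry heat in separate blobs instead, as Kumar suggested \cite{K}. We collect small hot squares near the lower wall, assemble them into larger ones, and take them apart again near the upper wall. The maximum principle makes the errors at the seams easy to control.

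\medskip
\noindent{\bf Proof of Theorem \ref{th3}.}
Let $n$ be large, and let $\eps\in(0,\frac1{10})$ be fixed later. For $0\le k\le n$ put
\[
\ell_k=\tfrac15\,2^{k-n},\qquad\delta=\ell_0,\qquad\eps_k=\frac\eps{(k+1)^2},\qquad t_k=\frac{2^k\delta^2}{(k+1)^2}.
\]
Constants $C$ are independent of $n$ and $\eps$, while $C_\eps$ may depend on $\eps$.

\smallskip
\noindent\emph{Step 1: moving a square.} A \emph{$k$-square} is an axis-parallel square $S$ of side $\ell_k$. We attach to it two smooth cutoffs $\xi_S$ and $\zeta_S$ with values in $[0,1]$, which move with $S$ under translations and have the following properties:
\begin{itemize}
\item $\zeta_S$ is supported in the interior of $S$ and equals $1$ near $\operatorname{supp}\xi_S$;
\item $\xi_S=1$ at the points of $S$ whose distance from $\partial S$ is at least $\eps_k\ell_k$, and $\xi_S$ is symmetric about the horizontal midline of $S$;
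\item their derivatives of order $j\le2$ are bounded by $C(\eps_k\ell_k)^{-j}$.
\end{itemize}
If the center of $S$ follows a smooth path $(y_1(t),y_2(t))$, put
\[
\V_S=\nabla^\perp\Big[\zeta_S\,\big(\dot y_2\,(x-y_1)-\dot y_1\,(z-y_2)\big)\Big].
\]
This flow is supported in $S$ and equals $\dot y$ on $\operatorname{supp}\xi_S$. It satisfies $|\nabla\V_S|\le C|\dot y|/(\eps_k^2\ell_k)$. For several moving squares with disjoint interiors, let $\V=\sum\V_S$ and $\xi=\sum\xi_S$. Then
\begin{equation}\label{transp}
\partial_t\xi_S+\V\cdot\nabla\xi_S=0\qquad\text{for each }S .
\end{equation}

\smallskip
\noindent\emph{Step 2: the schedule.} We define procedures $\mathcal P_k$ by induction. The procedure $\mathcal P_k$ takes place in $\{z\le3\ell_k\}$. It starts with no squares and ends with the row
\[
\big([0,\ell_k]+5\ell_k\mathbb Z\big)\times[2\ell_k,3\ell_k].
\]
In $\mathcal P_0$ this row is created and then rests for a time $\delta^2$. The procedure $\mathcal P_{k+1}$ consists of the following operations.
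\begin{enumerate}
\item Run $\mathcal P_k$.
\item Lift the resulting row by $3\ell_k$. Then slide the squares lying over $[5\ell_k,6\ell_k]+10\ell_k\mathbb Z$ to the left by $4\ell_k$.
\item Run $\mathcal P_k$ again, below the squares just moved.
\item Lift the new row by $2\ell_k$, and slide every second square as in (2).
\item The $k$-squares now tile $([0,2\ell_k]+10\ell_k\mathbb Z)\times[4\ell_k,6\ell_k]$. Replace each group of four by its union, a $(k+1)$-square.
\end{enumerate}
Operations (2) and (4) each take the time $t_k$. They are performed smoothly, with speed at most $C\ell_k/t_k$ and with zero velocity near their first and last instants. Creating and merging squares takes no time and changes only $\xi$, not the flow. The interiors of the squares never overlap.

The durations $\bar t_k$ of the procedures satisfy $\bar t_{k+1}=2\bar t_k+2t_k$. Hence
\[
\bar t:=\bar t_n=2^n\delta^2\Big(1+\sum_{k<n}(k+1)^{-2}\Big)\in[\delta/5,\delta].
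\]
The procedure $\mathcal P_n$ defines $\V$ on $D$ for $0\le t\le\bar t$. It ends with the single square $S_*=[0,\frac15]\times[\frac25,\frac35]$. For the second half of the period we run it backwards and upside down:
\[
\V(2\bar t-t,x,1-z)=(-V_1,V_2)(t,x,z).
\]
This gives a smooth $2\bar t$-periodic incompressible flow which vanishes near the walls.

\smallskip
\noindent\emph{Step 3: the cost.} During $\mathcal P_n$ exactly $4^{n-k}$ of the $k$-squares appear in $D$. For $k<n$, each of them moves for a time at most $t_k$, and then $|\nabla\V_S|\le C/(\eps_k^2t_k)$. Since $4^{n-k}\ell_k^2=1/25$ and $p>1$,
\begin{equation}\label{cost}
\langle|\nabla\V|^p\rangle\le\frac C{\bar t}\sum_{k<n}t_k^{1-p}\eps_k^{-2p}\le C_\eps\,\delta^{1-2p}.
\end{equation}
At any instant at most two rows of $k$-squares are present, that is, at most $C/\ell_k$ of them. Therefore
\begin{equation}\label{gradxi}
\int_D|\nabla\xi(t)|^2\le\sum_k\frac C{\ell_k\eps_k^2}\le\frac{C_\eps}\delta .
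\end{equation}

\smallskip
\noindent\emph{Step 4: the heat flux.} By the maximum principle, $0\le T\le1$. We follow $H(t)=\int_D(1-T)\xi$ during $\mathcal P_n$, starting from $H=0$. It changes in three ways.

First, between creations and mergers, \eqref{heat} and \eqref{transp} give $H'=\int_D\nabla T\cdot\nabla\xi$. The same identity holds for each square separately.

Second, merging four $k$-squares changes $\xi$ by at most $C\eps_k\ell_k^2$ in $L^1$. So all mergers together change $H$ by at most $C\sum_k4^{n-k}\ell_k^2\eps_k\le C\eps$.

Third, suppose that a row of $0$-squares is created at time $t_*$, and let $\xi^0$ be the sum of their cutoffs. Then $H$ jumps by $\int_D(1-T(t_*))\xi^0$. We compare this with the average of $\int_D(1-T)\xi^0$ over the resting time $[t_*,t_*+\delta^2]$. Since $T=1$ at $z=0$, we have $\int_{\{z<3\delta\}}(1-T)\le3\delta\int_{\{z<3\delta\}}|\nabla T|$. So the jump is at most
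\[
\int_{t_*}^{t_*+\delta^2}\!\!\int_D|\nabla T|\Big(|\nabla\xi^0|+\frac3\delta\mathbf 1_{\{z<3\delta\}}\Big).
\]
These time intervals do not overlap.

Adding the three contributions, and using the Cauchy--Schwarz inequality with \eqref{gradxi}, we obtain
\begin{align*}
\int_D(1-T(\bar t))\,\xi_{S_*}&\le C\eps+C\int_0^{\bar t}\!\!\int_D|\nabla T|\Big(|\nabla\xi|+\frac1\delta\mathbf 1_{\{z<3\delta\}}\Big)\\
&\le C\eps+C_\eps(\bar t\,\Nu)^{1/2}(\bar t/\delta)^{1/2}\le C\eps+C_\eps(\delta\,\Nu)^{1/2}.
\end{align*}

The function $\tilde T(t,x,z)=1-T(2\bar t-t,x,1-z)$ takes values in $[0,1]$ and equals $1$ at $z=0$. It solves $\tilde T_t+\V\cdot\nabla\tilde T=-\Delta\tilde T$ for $0\le t\le\bar t$. The argument above did not use the sign of the Laplacian, so it applies to $\tilde T$ as well. As $\xi_{S_*}$ is symmetric about $z=\frac12$, this gives the same bound for $\int_DT(\bar t)\,\xi_{S_*}$. Adding the two bounds,
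\[
\frac1{50}\le\int_D\xi_{S_*}\le C\eps+C_\eps(\delta\,\Nu)^{1/2}.
\]
Fix $\eps$ so that $C\eps\le1/100$. Then $\Nu\ge C^{-1}/\delta$. Given a large $A$, take the largest $n$ for which the right side of \eqref{cost} is at most $A^p$. Then $1/\delta\ge C^{-1}A^{p/(2p-1)}$, and the theorem follows. \qed

\section{\bf Discussions and open questions}\label{S5}

The three regimes of Theorem \ref{th1} can be read from the weights $r_k$ in Proposition \ref{P2}. The number $r_k$ is the share of the total resistance carried by the $k$-th layer of rolls. For $p>2$ most of it lies next to the wall, and for $p<2$ most of it lies in the bulk. For $p=2$ it is spread evenly over about $\log A$ layers. This suggests that, for $a=\mathrm{Id}$,
\[
\lim_{A\to\infty}\frac{(\log A)^{4/3}}{A^{2/3}}\sup_{\V\in\mathcal V_2(A)}\lambda_1(\V)=C_*\frac{|\partial\Omega|^{2/3}}{|\Omega|}
\]
with a universal constant $C_*$. We have not proved that this limit exists.

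The no-slip condition enters the case $p=2$ through Hardy's inequality. We do not know whether the logarithmic bound persists for flows that are merely tangent to the boundary. A fast slip along the wall makes our test function expensive, so some new idea is needed.

Theorem \ref{th3} and the construction in \cite{K} concern the mean heat flux. It is natural to expect that the principal eigenvalue also reaches the order $A^{2/3}$ at $p=2$, both for time-periodic planar flows and for steady flows in three dimensions. A proof would have to exclude small regions in which mass is trapped, and the mean flux does not detect these.

Finally, Corollary \ref{cor} uses the momentum equation only through the energy balance. Computations of steady planar rolls indicate the much smaller rate $\Nu\sim\Ra^{1/3}$ \cite{WGD}. It would be interesting to know whether testing \eqref{RB} with functions of $\psi^2+Ud$ can lower the exponent $1/2$.

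\begin{thebibliography}{99}
\bibitem{BHN} H. Berestycki, F. Hamel and N. Nadirashvili, \emph{Elliptic eigenvalue problems with large drift and applications to nonlinear propagation phenomena}, Comm. Math. Phys. 253 (2005), 451--480.
\bibitem{B} F. H. Busse, \emph{On Howard's upper bound for heat transport by turbulent convection}, J. Fluid Mech. 37 (1969), 457--477.
\bibitem{C} S. Childress, \emph{Alpha-effect in flux ropes and sheets}, Phys. Earth Planet. Inter. 20 (1979), 172--180.
\bibitem{CNO} A. Choffrut, C. Nobili and F. Otto, \emph{Upper bounds on Nusselt number at finite Prandtl number}, J. Differential Equations 260 (2016), 3860--3880.
\bibitem{CKRZ} P. Constantin, A. Kiselev, L. Ryzhik and A. Zlato\v s, \emph{Diffusion and mixing in fluid flow}, Ann. of Math. 168 (2008), 643--674.
\bibitem{DC} C. R. Doering and P. Constantin, \emph{Variational bounds on energy dissipation in incompressible flows. III. Convection}, Phys. Rev. E 53 (1996), 5957--5981.
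\bibitem{DT} C. R. Doering and I. Tobasco, \emph{On the optimal design of wall-to-wall heat transport}, Comm. Pure Appl. Math. 72 (2019), 2385--2448.
\bibitem{DV} M. D. Donsker and S. R. S. Varadhan, \emph{On a variational formula for the principal eigenvalue for operators with maximum principle}, Proc. Nat. Acad. Sci. USA 72 (1975), 780--783.
\bibitem{FP} A. Fannjiang and G. Papanicolaou, \emph{Convection enhanced diffusion for periodic flows}, SIAM J. Appl. Math. 54 (1994), 333--408.
\bibitem{GLZ} Y. Guo, Y. Lou and H. Zhang, \emph{Asymptotic behavior of the principal eigenvalue problems with large divergence-free drifts}, arXiv:2601.12342.
\bibitem{HCD} P. Hassanzadeh, G. P. Chini and C. R. Doering, \emph{Wall to wall optimal transport}, J. Fluid Mech. 751 (2014), 627--662.
\bibitem{Ho} C. J. Holland, \emph{A minimum principle for the principal eigenvalue for second-order linear elliptic equations with natural boundary conditions}, Comm. Pure Appl. Math. 31 (1978), 509--519.
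\bibitem{H} L. N. Howard, \emph{Heat transport by turbulent convection}, J. Fluid Mech. 17 (1963), 405--432.
\bibitem{IV} G. Iyer and T.-S. Van, \emph{Bounds on the heat transfer rate via passive advection}, SIAM J. Math. Anal. 54 (2022), 1927--1965.
\bibitem{Kr} R. H. Kraichnan, \emph{Turbulent thermal convection at arbitrary Prandtl number}, Phys. Fluids 5 (1962), 1374--1389.
\bibitem{K} A. Kumar, \emph{Three dimensional branching pipe flows for optimal scalar transport between walls}, Nonlinearity 37 (2024).
\bibitem{LL} S. Liu and Y. Lou, \emph{Monotonicity of principal eigenvalue for elliptic operators with incompressible flow: A functional approach}, arXiv preprint (2017).
\bibitem{LLZ} S. Liu, Y. Lou and M. Zhou, \emph{Principal eigenvalue for some elliptic operators with large drift: Neumann boundary conditions}, arXiv:2405.09031.
\bibitem{MDTY} F. Marcotte, C. R. Doering, J.-L. Thiffeault and W. R. Young, \emph{Optimal heat transfer and optimal exit times}, SIAM J. Appl. Math. 78 (2018), 591--608.
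\bibitem{T} I. Tobasco, \emph{Optimal cooling of an internally heated disc}, Phil. Trans. R. Soc. A 380 (2022), 20210040.
\bibitem{TD} I. Tobasco and C. R. Doering, \emph{Optimal wall-to-wall transport by incompressible flows}, Phys. Rev. Lett. 118 (2017), 264502.
\bibitem{WGD} B. Wen, D. Goluskin and C. R. Doering, \emph{Steady Rayleigh--B\'enard convection between no-slip boundaries}, J. Fluid Mech. 933 (2022), R4.
\end{thebibliography}

\end{document}
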